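\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\wid}{\operatorname{width}}
\newcommand{\Flt}{\operatorname{Flt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\inter}{\operatorname{int}}

\begin{document}

\title[Asymptotics of the finiteness threshold width]{The finiteness threshold width is asymptotically twice the dimension}
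\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The finiteness threshold width $w^\infty(d)$ is the least $w$ such that, for each $n$, only finitely many lattice $d$-polytopes with $n$ lattice points have width above $w$. We prove that
\[
2d-O(d^{2/3})\le w^\infty(d)\le 2(d-1)\,d^{-1/(d-1)}.
\]
Thus $w^\infty(d)/d\to 2$, and $w^\infty(5)\in\{4,5\}$.

The upper bound comes from an asymptotically sharp flatness theorem: a convex body in $\R^d$ without interior lattice points has lattice width at most $2d\,(d+1)^{-1/d}$. The best previous bound was $O(d\sqrt{\log d})$. The main step is to show that such a body has, for some $k$, a $k$-dimensional lattice projection of normalized volume at most $d^k$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{lattice polytope} is the convex hull of finitely many points of $\Z^d$, and its \emph{size} is the number of lattice points in it. From dimension three on, there are infinitely many lattice polytopes of a given size, even up to unimodular equivalence. Classifications therefore separate the thin polytopes, which come in infinite families, from the wide ones, which do not.

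To make this precise, let $K\subset\R^d$ be a \emph{convex body}, that is, a compact convex set with non-empty interior. For a linear functional $\ell$, let $\wid_\ell(K)$ be the length of the interval $\ell(K)$. The \emph{(lattice) width} of $K$ is
\[
\wid(K):=\min\{\wid_\ell(K):\ \ell\in(\Z^d)^*\setminus\{0\}\}.
\]
Blanco, Haase, Hofmann and Santos~\cite{BHHS} defined the \emph{finiteness threshold width} $w^\infty(d)$ as the least $w\in\N$ for which every size is shared by only finitely many classes of lattice $d$-polytopes of width $>w$. Blanco and Santos~\cite{BS} had shown that $w^\infty(3)=1$. The results of~\cite{BHHS} are $w^\infty(4)=2$ and, up to a polylogarithmic factor on the right, $d-2\le w^\infty(d)\le O(d^{4/3})$.

A convex body is \emph{hollow} if its interior contains no lattice point. Let $w_H(d)$ be the largest width of a hollow lattice $d$-polytope, and let the \emph{flatness constant} $\Flt(d)$ be the supremum of the widths of hollow convex bodies in $\R^d$. By~\cite[Theorem~1.7]{BHHS}, the function $w^\infty$ is non-decreasing and, for $d\ge3$,
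\begin{equation}\label{eq:sandwich}
w_H(d-2)\ \le\ w^\infty(d)\ \le\ w_H(d-1)\ \le\ \Flt(d-1).
\end{equation}
So progress on hollow bodies carries over to $w^\infty(d)$. The situation is as follows.

\begin{itemize}
\item The upper bound in~\cite{BHHS} uses the flatness estimates of~\cite{BLPS,Rud}. Reis and Rothvoss~\cite{RR} obtained a bound that is linear up to a power of $\log d$. After further improvements, the best bound known to us is $\Flt(d)=O(d\sqrt{\log d})$, due to Letwin, Reis and Rothvoss~\cite{LRR}.

\item Codenotti and Santos~\cite{CS} found the first hollow lattice polytopes wider than their dimension, by taking direct sums of dilated hollow bodies. Mayrhofer, Schade and Weltge~\cite{MSW} constructed hollow (non-lattice) $d$-simplices of width $2d-O(\sqrt d)$. These two papers together give $w^\infty(d)\ge 2d-o(d)$.

\item In small dimension, Averkov, Codenotti, Macchia and Santos~\cite{ACMS} proved $\Flt(3)<3.972$. The empty $4$-simplex of width four of Haase and Ziegler~\cite{HZ} gives $w^\infty(5)\ge4$; see~\cite[Remark~1.8]{BHHS}.
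\end{itemize}

In particular, the order of growth of $w^\infty(d)$ was open. We determine it, together with the leading constant.

\begin{theorem}[Section~\ref{sec:threshold}]\label{thm:main}
For $d\ge3$,
\[
2d-O(d^{2/3})\quad\le\quad w^\infty(d)\quad\le\quad \frac{2(d-1)}{d^{1/(d-1)}}.
\]
In particular, $\lim_{d\to\infty}w^\infty(d)/d=2$.
\end{theorem}

The upper bound is also strong in the first two open dimensions.

\begin{corollary}\label{coro:small}
$w^\infty(5)\in\{4,5\}$ and $w^\infty(6)\in\{4,5,6\}$. In particular, only finitely many empty $5$-simplices (lattice $5$-polytopes of size six) have width larger than five.
\end{corollary}

\begin{proof}
We have $4\le w^\infty(5)\le w^\infty(6)$, while $8/5^{1/4}<6$ and $10/6^{1/5}<7$.
\end{proof}

In the lower bound of Theorem~\ref{thm:main} only the error term is new. The upper bound follows from~\eqref{eq:sandwich} and a linear flatness theorem.

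\begin{theorem}[Section~\ref{sec:threshold}]\label{thm:flat}
Every hollow convex body in $\R^d$ has width at most $2d\,(d+1)^{-1/d}$. Hence $\Flt(d)=(2-o(1))\,d$.
\end{theorem}

The first values, rounded up, are these:
\[
\begin{array}{c|ccccccc}
d&1&2&3&4&5&6&7\\ \hline
\Flt(d)\le&1&2.31&3.78&5.35&6.99&8.68&10.41
\end{array}
\]

We reach width through volume. A \emph{lattice projection} is a linear map $\pi:\R^d\to\R^k$ with $\pi(\Z^d)=\Z^k$, where $1\le k\le d$; the identity is allowed. In $\R^k$ we write $\vol$ for Lebesgue measure and $\Vol:=k!\vol$ for normalized volume.

\begin{theorem}[Section~\ref{sec:projection}]\label{thm:proj}
For every hollow convex body $K\subset\R^d$ there is a lattice projection $\pi:\R^d\to\R^k$ with $\Vol(\pi K)\le d^k$.
\end{theorem}

The base $d$ is optimal in every dimension. Indeed, the $d$-th dilation of a unimodular $d$-simplex is hollow, and each of its lattice projections is the $d$-th dilation of a lattice polytope. For comparison, Kannan and Lov\'asz~\cite{KL} proved this statement with $\vol$ in place of $\Vol$. In~\cite{LRR} a projection with $\vol(\pi K)^{1/k}=O(\log^{3/2}d)$ is found, a bound that is better than ours for small $k$ and worse for $k$ proportional to $d$.

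\begin{remark}\label{rem:credit}
Two ingredients come from recent work of others.

Our proof of Theorem~\ref{thm:proj} adapts the method of OpenAI's proof of Fujita's freeness conjecture~\cite{OF}. From there we take the idea of minimizing an exponential sum of vanishing orders over bases and valuations. We also take the idea of excluding a positive-dimensional center by a tangential variation and the Brunn--Minkowski inequality. The theorem of~\cite{OF} concerns multiples of an ample line bundle and does not give Theorem~\ref{thm:proj}. What we need is a numerical criterion, in the spirit of Angehrn and Siu~\cite{AS}. To obtain it we bound Hilbert functions of subvarieties by means of lattice projections. We also use all degrees at once, with a variable weight, which produces the sharp constant $d$ rather than $d+1$.

To pass from Theorem~\ref{thm:proj} to Theorem~\ref{thm:flat} we use an inequality conjectured by Makai. Lian and Xue~\cite{LX} deduced it from OpenAI's solution of the symmetric Mahler conjecture~\cite{OM}. We give a short direct proof, so that no result of these preprints is assumed here.
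\end{remark}

Section~\ref{sec:initial} turns lower bounds on the volumes of projections into a growth estimate for initial exponents of Laurent polynomials. Section~\ref{sec:projection} uses that estimate to prove Theorem~\ref{thm:proj}. Makai's inequality is proved in Section~\ref{sec:makai}, and Theorems~\ref{thm:flat} and~\ref{thm:main} in Section~\ref{sec:threshold}.

Our methods leave the following open.

\begin{question}
Is $w^\infty(5)=4$? It would suffice to rule out hollow lattice $4$-polytopes of width exactly five.
\end{question}

\begin{question}
How does $2d-w^\infty(d)$ grow? Theorem~\ref{thm:main} places it between $2\log d-O(1)$ and $O(d^{2/3})$.
\end{question}

\section{Lattice projections and initial exponents}\label{sec:initial}

Call a convex body $K\subset\R^d$ \emph{large} if $\Vol(\pi K)>d^k$ for every lattice projection $\pi:\R^d\to\R^k$. This property is invariant under translations. In this section and the next, $K$ is a fixed large convex body with $0\in\inter K$. Our goal is to show that no translate of $K$ is hollow. Throughout, $0\in\N$.

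\subsection*{Counting projected lattice points}

\begin{lemma}\label{lemma:count}
There are $\rho_0>d$ and $m_0\in\N$ such that
\[
k!\,|\pi(mK\cap\Z^d)|\ge(\rho_0m)^k
\]
for all integers $m\ge m_0$ and all lattice projections $\pi:\R^d\to\R^k$.
\end{lemma}

\begin{proof}
Otherwise there are a fixed $k$, integers $m_i\to\infty$ and lattice projections $\pi_i:\R^d\to\R^k$ with
\begin{equation}\label{eq:few}
\limsup_{i\to\infty}\ k!\,|\pi_i(m_iK\cap\Z^d)|/m_i^k\le d^k.
\end{equation}

First consider a fixed $\pi$. Each fiber over a point of $\Z^k$ contains a coset of the lattice $\Z^d\cap\ker\pi$ in $\Z^d$. So there is a constant $c$ such that, for every $x$ in such a fiber, $x+cK$ contains a lattice point of that fiber. Hence $\pi(mK\cap\Z^d)\supset(m-c)\pi K\cap\Z^k$ for $m\ge c$, and the latter set has $(\vol(\pi K)+o(1))m^k$ elements. Since $K$ is large, \eqref{eq:few} shows that no subspace equals $\ker\pi_i$ for infinitely many $i$. In particular $k<d$.

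Now fix $L\ge1$ and put $\Lambda_i=\Z^d\cap\ker\pi_i$. Only finitely many subspaces are spanned by integer vectors of length at most $L$. So, for large $i$, we have $m_i\ge L$ and the vectors of $\Lambda_i$ of length at most $L$ lie in a subspace of dimension $d-k-1$. A set of diameter at most $L$ then contains $O(L^{d-k-1})$ points of any coset of $\Lambda_i$, since these points lie in a translate of that subspace and have mutual distances at least one. Here and below the implied constants depend only on $K$.

Each fiber of $\pi_i$ in $m_iK$ is covered by $O((m_i/L)^{d-k})$ sets of diameter at most $L$, so it contains $O(m_i^{d-k}/L)$ lattice points. As $m_iK$ has $\Omega(m_i^d)$ lattice points, we get $|\pi_i(m_iK\cap\Z^d)|=\Omega(Lm_i^k)$. For large $L$ this contradicts~\eqref{eq:few}.
\end{proof}

Let $T=(\CC^*)^d$, and let $R=\CC[x_1^{\pm1},\dots,x_d^{\pm1}]$ be its coordinate ring. For $m\in\N$, let $R_m$ be the span of the monomials $x^a$ with $a\in mK\cap\Z^d$. Then
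\[
\CC=R_0\subset R_1\subset\cdots,\qquad R_mR_{m'}\subset R_{m+m'},\qquad \dim R_m=O((m+1)^d).
\]

\begin{lemma}\label{lemma:hilbert}
Let $Z\subset T$ be an irreducible subvariety of dimension $k\ge1$. Then $k!\dim(R_m|_Z)\ge(\rho_0m)^k$ for all $m\ge m_0$.
\end{lemma}

\begin{proof}
After renumbering, $\CC(Z)$ is a finite extension of the rational function field $\CC(x_1,\dots,x_k)$. The lexicographically least exponent defines a valuation of $\CC(x_1,\dots,x_k)$ with value group $\Z^k$. Extend it to a valuation $\lambda$ of $\CC(Z)$. The value group of $\lambda$ is torsion-free and contains $\Z^k$ with finite index. So the image of the homomorphism $a\mapsto\lambda(x^a|_Z)$, defined on $\Z^d$, is free of rank $k$. Identifying this image with $\Z^k$ gives a lattice projection $\pi$. Functions with distinct values of $\lambda$ are linearly independent over $\CC$. Hence $\dim(R_m|_Z)\ge|\pi(mK\cap\Z^d)|$, and Lemma~\ref{lemma:count} applies.
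\end{proof}

\subsection*{Monomial valuations}

Let $\mu:Y\to T$ be a proper birational morphism with $Y$ smooth. Let $t_1,\dots,t_d$ be regular parameters at a point $y\in Y$ in which the Jacobian of $\mu$ is a unit times a monomial $\prod t_i^{a_i-1}$. For $\omega\in\R_{\ge0}^d$ and $f\in R\setminus\{0\}$ put
\[
v(f):=\min\{\omega\cdot\alpha:\ t^\alpha\text{ occurs in the Taylor series of }f\circ\mu\text{ at }y\}.
\]
We call $v$ a \emph{monomial valuation} (the usual term is quasi-monomial). Its \emph{log discrepancy} is $A(v):=\sum a_i\omega_i$, which depends only on $v$. We allow the \emph{trivial} valuation, given by $\omega=0$; all others have $A(v)>0$.

Let $C$ be the component through $y$ of the locus where all $t_i$ with $\omega_i>0$ vanish. The \emph{center} of $v$ is the closure of $\mu(C)$ in $T$. For a prime divisor $E$ on $Y$ we write $A(E):=A(\ord_E)\ge1$. For an ideal $\mathfrak a=(g_1,\dots,g_r)$ with non-zero generators, we write $v(\mathfrak a)=\min v(g_i)$ and $|\mathfrak a|^2=\sum|g_i|^2$.

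We use the following standard facts. For (V1) and (V2) see~\cite[Sections~3--5]{JM}. Fact (V3) follows from (V2) and a change of variables on a log resolution; see~\cite[Section~9.3.D]{Laz}.

\begin{enumerate}
\item[(V1)] The valuation $v$ is unchanged if $y$ is replaced by a general point of $C$, and the $t_i$ of positive weight are completed in any way to regular parameters at that point, the added parameters having weight zero.

\item[(V2)] Let $f_1,\dots,f_J\in R\setminus\{0\}$. Take a log resolution of $\prod f_j$, and let $\sum E_i$ be its simple normal crossing divisor, exceptional components included. For every monomial valuation $v$ there are $\omega_i\ge0$ such that the $E_i$ with $\omega_i>0$ have a common point and
\[
v(f_j)=\sum_i\omega_i\ord_{E_i}(f_j)\quad\text{for all }j,\qquad A(v)\ge\sum_i\omega_iA(E_i).
\]
Conversely, any such weights define a monomial valuation for which both relations are equalities.

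\item[(V3)] For non-zero ideals $\mathfrak a_j\subset R$ and reals $c_j\ge0$, the function $\prod|\mathfrak a_j|^{-2c_j}$ is integrable near $z\in T$ if and only if $\sum c_jv(\mathfrak a_j)<A(v)$ for all non-trivial monomial valuations $v$ whose center contains $z$.
\end{enumerate}

We also need the summation formula for multiplier ideals, due to Takagi~\cite{Tak} for two summands and to Jow and Miller~\cite[Corollary~2]{JoM} in general:
\[
\mathcal J\big((\mathfrak a_1+\dots+\mathfrak a_r)^c\big)=\sum_{\lambda_j\ge0,\ \sum\lambda_j=c}\mathcal J(\mathfrak a_1^{\lambda_1}\cdots\mathfrak a_r^{\lambda_r}).
\]
A sum of ideals in a local ring is the unit ideal only if one summand is. So the formula gives:
\begin{enumerate}
\item[(V4)] If $g_j\in R\setminus\{0\}$, $c>0$ and $(\sum|g_j|^2)^{-c}$ is integrable near $z$, then so is $\prod|g_j|^{-2\lambda_j}$ for some $\lambda_j\ge0$ with $\sum\lambda_j=c$.
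\end{enumerate}

The next lemma lets us treat a sum of two valuations as if it were a valuation. The summation formula is used for a similar purpose by Xu and Zhuang~\cite{XZ}.

\begin{lemma}\label{lemma:sum}
Let $v,v'$ be non-trivial monomial valuations whose centers have a common point $z$. Let $f_1,\dots,f_J\in R\setminus\{0\}$ and $\varepsilon>0$. Then there is a monomial valuation $v''$ with
\[
A(v'')=A(v)+A(v'),\qquad v''(f_j)\ge v(f_j)+v'(f_j)-\varepsilon\quad\text{for all }j.
\]
\end{lemma}

\begin{proof}
Put $a=A(v)+A(v')$ and $\alpha_j=v(f_j)+v'(f_j)$. Indices with $\alpha_j=0$ impose no condition, so we discard them. If none remain, a multiple of $v$ works. For $L>0$ put $n_j=\lceil L/\alpha_j\rceil$, $g_j=f_j^{n_j}$ and $c=a/L$.

If $\lambda_j\ge0$ and $\sum\lambda_j=c$, then
\[
\sum\lambda_jv(g_j)+\sum\lambda_jv'(g_j)\ge cL=A(v)+A(v').
\]
So $v$ or $v'$ violates the condition in (V3), and $\prod|g_j|^{-2\lambda_j}$ is not integrable near $z$. By (V4), neither is $(\sum|g_j|^2)^{-c}$. By (V3), some non-trivial $v''$ satisfies $c\,v''(g_j)\ge A(v'')$ for all $j$. Rescale it so that $A(v'')=a$. Then $v''(f_j)\ge L/n_j$, which tends to $\alpha_j$ as $L\to\infty$.
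\end{proof}

\subsection*{Growth of initial exponents}

Fix $c_0\in\N$ with $[0,1]^d\subset c_0K$. Fix also a real number $\rho$ and an integer $s$ with
\begin{equation}\label{eq:rho}
d<\rho<\rho_0,\qquad s-c_0\ge m_0,\qquad \rho_0(s-c_0)\ge\rho s.
\end{equation}
These constants depend only on $K$.

Let $v$ be a monomial valuation whose center $Z$ has dimension $k\ge1$. The trivial valuation, with $Z=T$, is included. By (V1) and generic smoothness, we may assume that $z=\mu(y)$ is a smooth point of $Z$ and that $C\to Z$ is a submersion at $y$. Since $y$ is general in $C$, we may also assume that the Jacobian of $\mu$ is a unit times a monomial in the parameters of positive weight.

After renumbering, the functions $u_i=x_i-z_i$, $1\le i\le k$, are local coordinates on $Z$ at $z$. Their pullbacks and the parameters of positive weight are part of a system of regular parameters
\[
(t_1,\dots,t_{d-k},u_1,\dots,u_k)
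\]
at $y$. In this system $v$ has weights $(\omega,0)$, for some $\omega\in\R_{\ge0}^{d-k}$.

Order the monomials $t^\tau u^b$ first by $\omega\cdot\tau$, then by $|b|:=\sum b_i$, and then lexicographically. This is a well-order compatible with multiplication. For $f\in R\setminus\{0\}$, let
\[
\ini(f)=(\tau(f),b(f))\in\N^{d-k}\times\N^k
\]
be the exponent of the least monomial in the Taylor series of $f\circ\mu$. Then $\ini(fg)=\ini(f)+\ini(g)$ and $v(f)=\omega\cdot\tau(f)$. By Gaussian elimination, the number of initial exponents of a finite-dimensional space of power series equals its dimension.

For $\varepsilon>0$, let $v_\varepsilon$ be the monomial valuation with weights $(\omega,\varepsilon,\dots,\varepsilon)$. The numbers $\omega\cdot\tau$, $\tau\in\N^{d-k}$, form a closed discrete set. So, for each $f$ and all sufficiently small $\varepsilon$,
\begin{equation}\label{eq:veps}
v_\varepsilon(f)=v(f)+\varepsilon|b(f)|,\qquad A(v_\varepsilon)=A(v)+k\varepsilon.
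\end{equation}
Finally, for $\tau\in\N^{d-k}$ and $m\in\N$, put
\[
B_{\tau,m}:=\{b\in\N^k:\ (\tau,b)\in\ini(R_m\setminus\{0\})\},\qquad r_{\tau,m}:=(k!\,|B_{\tau,m}|)^{1/k}.
\]

\begin{lemma}\label{lemma:growth}
If $B_{\tau,m}\ne\emptyset$, then $r_{\tau,m+s}\ge r_{\tau,m}+\rho s$.
\end{lemma}

\begin{proof}
Let $g\in R$ with $g|_Z\neq0$. The terms of $g\circ\mu$ of weight zero form the Taylor series of its restriction to $C$. Since $\mu$ maps $C$ into $Z$, this is the Taylor series of $g|_Z$ in the coordinates $u$. Hence $\ini(g)=(0,b)$, where $b$ is the initial exponent of $g|_Z$. It follows that $\Gamma:=B_{0,s-c_0}$ has at least $\dim(R_{s-c_0}|_Z)$ elements. By Lemma~\ref{lemma:hilbert} and~\eqref{eq:rho}, we get $(k!\,|\Gamma|)^{1/k}\ge\rho s$.

The squarefree monomials in $u_1,\dots,u_k$ lie in $R_{c_0}$. Therefore
\[
B_{\tau,m+s}\supset B_{\tau,m}+\Gamma+\{0,1\}^k.
\]
With $Q=[0,1]^k$, this gives $B_{\tau,m+s}+Q\supset(B_{\tau,m}+Q)+(\Gamma+Q)$. Every finite $B\subset\Z^k$ has $\vol(B+Q)=|B|$, so the Brunn--Minkowski inequality yields
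\[
|B_{\tau,m+s}|^{1/k}\ge|B_{\tau,m}|^{1/k}+|\Gamma|^{1/k}.\qedhere
\]
\end{proof}

\begin{corollary}\label{coro:moment}
Let $0<q<1$, let $M\ge s$ be an integer, and put $\bar B_{\tau,m}:=B_{\tau,\min(m,M)}$. Then, for every $\tau$,
\[
\sum_{m\ge0}q^m\sum_{b\in\bar B_{\tau,m}}\Big(|b|+\frac k2\Big)\ \ge\ \frac{k\rho s}{q^{-s}-1}\sum_{m=0}^{M-s}q^m\,|\bar B_{\tau,m}|.
\]
\end{corollary}

\begin{proof}
Write $r_m=r_{\tau,\min(m,M)}$ and $S=\sum_{m\ge0}q^mr_m^{k+1}<\infty$. The inner sum on the left is the integral of $\xi_1+\dots+\xi_k$ over $\bar B_{\tau,m}+[0,1]^k$. Among subsets of $\R^k_{\ge0}$ of the same volume, this integral is least for the simplex $\{\sum\xi_i\le r_m\}$, where it equals $k\,r_m^{k+1}/(k+1)!$. So the left-hand side is at least $kS/(k+1)!$.

For $m\le M-s$, Lemma~\ref{lemma:growth} gives
\[
r_{m+s}^{k+1}-r_m^{k+1}\ge(k+1)\rho s\,r_m^k=(k+1)!\,\rho s\,|\bar B_{\tau,m}|.
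\]
This also holds when $\bar B_{\tau,m}$ is empty. For $m>M-s$ the difference on the left is non-negative. Multiply by $q^m$ and sum over $m\ge0$. Since $\sum q^mr_{m+s}^{k+1}\le q^{-s}S$, we obtain
\[
(q^{-s}-1)S\ge(k+1)!\,\rho s\sum_{m=0}^{M-s}q^m|\bar B_{\tau,m}|.\qedhere
\]
\end{proof}

\section{Hollow bodies have a projection of small volume}\label{sec:projection}

\subsection*{A minimization problem}

We choose some more constants, in the following order. First fix $\nu$ and $\kappa$ with
\[
d<\nu<\kappa<\rho,
\]
and put $\theta(N):=\rho s/(e^{s/N}-1)$ for real $N>0$. Since $\theta(N)/N\to\rho$, there is an $N_0\ge1$ with $\theta(N)>\kappa N+\frac12$ for all $N\ge N_0$.

Next, put $H(N):=(1-e^{-1/N})\sum_{m\ge0}e^{-m/N}\dim R_m$. Since $H(N)=O(N^d)$ and $\nu>d$, there is an $N_1>N_0$ with
\begin{equation}\label{eq:N1}
\log H(N_1)-\nu\log N_1<-\nu\log N_0.
\end{equation}

Finally, $\eta:=e^{-(M-s)/N_1}\dim R_M$ tends to zero as $M\to\infty$. So we can fix an integer $M\ge s$ with
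\begin{equation}\label{eq:M}
(1-\eta)\,\theta(N)>\kappa N+\tfrac12\qquad\text{for all }N\in[N_0,N_1].
\end{equation}

Let $J=\dim R_M$. Call a basis $\mathbf f=(f_1,\dots,f_J)$ of $R_M$ \emph{filtered} if, for each $m\le M$, its first $\dim R_m$ elements span $R_m$. Let $m_j$ be the least $m$ with $j\le\dim R_m$, so that $f_j\in R_{m_j}$. For $0<q<1$ and any reals $\gamma_j$ we have
\begin{equation}\label{eq:abel}
\sum_{j=1}^Jq^{m_j}\gamma_j=(1-q)\sum_{m\ge0}q^m\sum_{j:\,m_j\le m}\gamma_j.
\end{equation}

For $N\in[N_0,N_1]$, a filtered basis $\mathbf f$ and a monomial valuation $v$, define
\begin{align*}
\Phi(N,\mathbf f,v)&:=\sum_{j=1}^Je^{-m_j/N-v(f_j)},\\
F(N,\mathbf f,v)&:=\log\Phi(N,\mathbf f,v)+\kappa NA(v)-\nu\log N.
\end{align*}
Since $f_1$ is a non-zero constant and $m_1=0$, we always have $\Phi\ge1$. The \emph{weights} of the triple $(N,\mathbf f,v)$ are the numbers $p_j:=e^{-m_j/N-v(f_j)}/\Phi$. They are positive and add up to one.

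\begin{lemma}\label{lemma:minimum}
The function $F$ attains its minimum, and every minimizer has $N>N_0$.
\end{lemma}

\begin{proof}
By the \emph{numerical data} of a log resolution of $\prod f_j$ we mean the integers $A(E_i)$ and $\ord_{E_i}(f_j)$, together with the list of index sets $I$ for which $\bigcap_{i\in I}E_i\ne\emptyset$. We claim that log resolutions for all filtered bases can be chosen so that only finitely many numerical data occur.

Filtered bases form an algebraic variety. Let $S$ be an irreducible subvariety of it, and take a log resolution of the generic member of $S$ over the algebraic closure of $\CC(S)$. It is defined over a finite extension of $\CC(S)$, so it spreads out to a family over a variety $S'$ that dominates $S$. By generic smoothness, after shrinking $S'$ all fibers are log resolutions with the same numerical data. This takes care of a dense open subset of $S$, and the claim follows by Noetherian induction.

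By (V2), minimizing $F$ now amounts to minimizing finitely many functions
\[
(N,\omega)\mapsto\log\sum_j e^{-m_j/N-\sum_{i\in I}\omega_i\ord_{E_i}(f_j)}+\kappa N\sum_{i\in I}\omega_iA(E_i)-\nu\log N
\]
on $[N_0,N_1]\times\R_{\ge0}^I$. Each is continuous and tends to infinity with $\omega$, because its first term is non-negative. So the minimum is attained.

For $N=N_0$ we have $F\ge-\nu\log N_0$. For $N=N_1$ and trivial $v$, identity~\eqref{eq:abel} gives $\Phi\le H(N_1)$. By~\eqref{eq:N1} this yields a smaller value of $F$.
\end{proof}

\begin{lemma}\label{lemma:point}
If $(N,\mathbf f,v)$ minimizes $F$, then the center of $v$ is a point.
\end{lemma}

\begin{proof}
Suppose that the center has dimension $k\ge1$. We use the initial exponents attached to $v$ in Section~\ref{sec:initial}, and put $q=e^{-1/N}$.

Choose a filtered basis $\mathbf g$ with pairwise distinct initial exponents. The initial exponent of a linear combination of the $g_j$ is the least one among the $g_j$ involved. So each subspace $\{f\in R_m: v(f)\ge t\}$, with $m\le M$ and $t\in\R$, is spanned by the $g_j$ that it contains. It therefore contains at least as many $g_j$ as $f_j$. Hence
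\[
\sum_{j:\,m_j\le m}e^{-v(g_j)}\le\sum_{j:\,m_j\le m}e^{-v(f_j)}\qquad\text{for all }m.
\]
By~\eqref{eq:abel}, the triple $(N,\mathbf g,v)$ is also a minimizer. Let $\Phi$ and $p_j$ refer to it.

The right derivative of $F(N,\mathbf g,v_\varepsilon)$ at $\varepsilon=0$ is non-negative. By~\eqref{eq:veps}, this says
\begin{equation}\label{eq:upper}
\sum_jp_j|b(g_j)|\le k\kappa N.
\end{equation}

On the other hand, $j\mapsto\ini(g_j)$ is a bijection from $\{j:m_j\le m\}$ to the set of pairs $(\tau,b)$ with $b\in\bar B_{\tau,m}$. Multiply the inequality of Corollary~\ref{coro:moment} by $(1-q)e^{-\omega\cdot\tau}$ and sum over $\tau$. Using~\eqref{eq:abel} on both sides, we get
\begin{align*}
\Phi\sum_jp_j\Big(|b(g_j)|+\frac k2\Big)
&\ge k\,\theta(N)\Big(\Phi-(1-q)\sum_{m>M-s}q^m\sum_{j:\,m_j\le m}e^{-v(g_j)}\Big)\\
&\ge k\,\theta(N)\,(\Phi-q^{M-s}J)\\
&\ge k\,\theta(N)\,(1-\eta)\,\Phi.
\end{align*}
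The last step uses $q^{M-s}J\le\eta$ and $\Phi\ge1$. By~\eqref{eq:M} we conclude that $\sum_jp_j|b(g_j)|>k\kappa N$, contradicting~\eqref{eq:upper}.
\end{proof}

\begin{proposition}\label{prop:divisor}
There are a point $z\in T$, non-zero $f_j\in R_{m_j}$ and reals $c_j>0$, for $1\le j\le J$, such that:
\begin{enumerate}
\item $\sum c_jm_j<1$.
\item $\sum c_jv(f_j)=A(v)$ for some monomial valuation $v$ with center $\{z\}$.
\item $\sum c_jv'(f_j)\le A(v')$ for every monomial valuation $v'$ whose center contains $z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(N,\mathbf f,v)$ be a minimizer of $F$, with weights $p_j$. By Lemma~\ref{lemma:point}, the center of $v$ is a point $z$. Put $c_j=p_j/(\kappa N)$.

Since $N>N_0$, we have
\[
0\ge\frac{\partial F}{\partial N}=\frac1{N^2}\sum p_jm_j+\kappa A(v)-\frac\nu N.
\]
Thus $\sum c_jm_j\le\nu/\kappa<1$, which is (1).

The function $t\mapsto F(N,\mathbf f,tv)$, for $t>0$, has a minimum at $t=1$. The vanishing of its derivative there is (2).

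For (3) we may assume that $v'$ is non-trivial. Apply Lemma~\ref{lemma:sum} to $v$ and $tv'$, with $t>0$, and let $\varepsilon\to0$. Minimality gives
\[
\log\sum_je^{-m_j/N-v(f_j)-tv'(f_j)}+\kappa N\big(A(v)+tA(v')\big)-\nu\log N\ \ge\ F(N,\mathbf f,v).
\]
Equality holds at $t=0$, so the derivative of the left-hand side at $t=0$ is non-negative. This is (3).
\end{proof}

\subsection*{From the minimizer to a lattice point}

We use H\"ormander's $L^2$ theorem in the following form~\cite[Chapter~5]{Dem12}. Let $X$ be a Stein manifold of dimension $d$ with a K\"ahler form $\beta$, not necessarily complete. Let $\varphi$ be a plurisubharmonic function with $i\partial\bar\partial\varphi\ge\varepsilon\beta$ for some $\varepsilon>0$. Then every $\bar\partial$-closed $(d,1)$-form $g$ with $\int|g|_\beta^2e^{-2\varphi}\beta^d<\infty$ equals $\bar\partial U$ for a $(d,0)$-form $U$ with $\int i^{d^2}U\wedge\bar U\,e^{-2\varphi}<\infty$.

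\begin{proof}[Proof of Theorem~\ref{thm:proj}]
Every large body is a translate of one with the origin in its interior. So it suffices to show that $p+\inter K$ contains a lattice point, for each $p\in\R^d$.

Let $h(\xi)=\max_{a\in K}a\cdot\xi$. Since $0\in\inter K$, the function $h$ is at least a positive multiple of $\|\xi\|$. For $x\in T$ write $\xi=(\log|x_1|,\dots,\log|x_d|)$. With the data of Proposition~\ref{prop:divisor} and $0<\varepsilon,\delta<1$, put
\[
\varphi(x):=p\cdot\xi+(1-\delta)\sum_jc_j\log|f_j(x)|+\varepsilon\log\|x-z\|+\varepsilon\log(1+\|x\|^2).
\]
This function is plurisubharmonic on $T$. It satisfies $i\partial\bar\partial\varphi\ge\varepsilon\beta$ for the K\"ahler form $\beta=i\partial\bar\partial\log(1+\|x\|^2)$.

We have $\log|f_j|\le m_jh(\xi)+O(1)$, and each of the last two logarithms is at most $2\|\xi\|+O(1)$. By part (1) of the proposition we can fix $\varepsilon$ so small that, for every $\delta$,
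\begin{equation}\label{eq:phi}
\varphi(x)\le p\cdot\xi+h(\xi)+O(1)\qquad\text{on }T.
\end{equation}
The valuation $v$ in part (2) is positive on the maximal ideal $\mathfrak m_z$ of $z$. Fix $\delta$ with $\delta A(v)\le\varepsilon v(\mathfrak m_z)$. By (2) and (V3), the function $e^{-2\varphi}$ is not integrable near $z$. By (3) and (V3), the function $\prod|f_j|^{-2(1-\delta)c_j}$ is integrable on an open neighborhood $W$ of $z$. So $e^{-2\varphi}$ is locally integrable on $W\setminus\{z\}$.

Let $\chi$ be a smooth function with compact support in $W$ that equals $1$ near $z$. Let $\Theta=\bigwedge_i dx_i/x_i$. Apply H\"ormander's theorem to $\bar\partial\chi\wedge\Theta$, which has compact support in $W\setminus\{z\}$. We get a function $u$ with $\bar\partial u=\bar\partial\chi$ and $\int_T|u|^2e^{-2\varphi}<\infty$, with respect to Haar measure on $T$. Then $G:=\chi-u$ is holomorphic on $T$. It is not zero, because $\int_T|\chi|^2e^{-2\varphi}=\infty$.

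By~\eqref{eq:phi} and the compact support of $\chi$, the function $|G|^2e^{-2p\cdot\xi-2h(\xi)}$ is integrable on $T$. Expand $G=\sum_{a\in\Z^d}G_ax^a$ as a Laurent series. Parseval's identity on each torus $\{\xi=\text{const}\}$ gives
\[
\sum_{a\in\Z^d}|G_a|^2\int_{\R^d}e^{2((a-p)\cdot\xi-h(\xi))}\,d\xi<\infty.
\]
If $a-p\notin\inter K$, then $(a-p)\cdot\xi_0\ge h(\xi_0)$ for some $\xi_0\ne0$. The integrand is then bounded away from zero within distance one of the ray through $\xi_0$, so the integral diverges. Hence every $a$ with $G_a\ne0$ is a lattice point in $p+\inter K$.
\end{proof}

\section{The volume of convex bodies of given width}\label{sec:makai}

In this section $K\subset\R^d$ is an arbitrary convex body and $\pi$ is the usual constant. The polar of the difference body of $K$ is $(K-K)^\circ=\{\ell:\wid_\ell(K)\le1\}$.

As said in Remark~\ref{rem:credit}, the following inequality is known~\cite{LX}. The proof below borrows from~\cite{OM} the idea of combining a planar conformal map with a Lelong number estimate for high powers. The map $\zeta\mapsto e^\zeta-1$ turns out to fit the non-symmetric problem exactly.

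\begin{proposition}\label{prop:makai}
$\Vol(K)\cdot\vol((K-K)^\circ)\ge d+1$.
\end{proposition}

\begin{proof}
By continuity we may assume that $K$ is a polytope. Let $p_1,\dots,p_r$ be its vertices, and put $n=d+1$ and $a_j=(p_j,1)\in\R^n$. The letter $I$ ranges over the index sets for which $(a_j)_{j\in I}$ is a basis of $\R^n$. The absolute value $V_I$ of the determinant of this basis is the normalized volume of $\conv\{p_j:j\in I\}$.

The map $\zeta\mapsto e^\zeta-1$ is a biholomorphism from the convex domain
\[
D:=\{\zeta\in\CC:\ |\operatorname{Im}\zeta|<\pi/2,\ \operatorname{Re}\zeta<\log(2\cos\operatorname{Im}\zeta)\}
\]
onto the unit disc. Let $\Omega=\{z\in\CC^n: a_j\cdot z\in D\text{ for all }j\}$. For $\vartheta\in(-\pi,\pi)^I$, let $z_I(\vartheta)\in\CC^n$ be the solution of
\[
a_j\cdot z=\log(1+e^{i\vartheta_j})=\log(2\cos(\vartheta_j/2))+i\vartheta_j/2,\qquad j\in I.
\]
Put $S_I=\{\vartheta:z_I(\vartheta)\in\overline\Omega\}$. We bound $\sum_I\vol(S_I)$ from both sides.

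\smallskip
\emph{Lower bound.} Let $g_j=e^{a_j\cdot z}-1$, and for an integer $q\ge1$ let $\Psi=\sum_j|g_j|^{2q}$ on $\Omega$. The sets $\{\Psi\le c\}$ with $c<1$ are compact. The function $\Psi$ vanishes only at the origin, near which it is comparable to $\|z\|^{2q}$. By the theory of generalized Lelong numbers~\cite[Sections~3 and~5]{Dem93}, the quantity
\[
\frac{n!}{(\pi c)^n}\int_{\{\Psi<c\}}\det\Big(\frac{\partial^2\Psi}{\partial z_\alpha\partial\bar z_\beta}\Big)\,d\!\vol
\]
is non-decreasing in $c\in(0,1)$. Its limit as $c\to0$ is the Lelong number with weight $\frac12\log\Psi$, which equals $q^n$ by Demailly's comparison theorem. Letting $c\to1$ and using the Cauchy--Binet formula, we get
\begin{equation}\label{eq:mass}
\sum_I\int_{\{\Psi<1\}}\Big|\det\frac{\partial(g_j^q)_{j\in I}}{\partial z}\Big|^2d\!\vol\ \ge\ \frac{(\pi q)^n}{n!}.
\end{equation}

The map $(g_j)_{j\in I}$ is injective on $\Omega$. In the $I$-th integral substitute $g_j=\sigma_j^{1/(2q)}e^{i\vartheta_j}$ for $j\in I$, and write $z_{I,q}(\sigma,\vartheta)$ for the solution of $a_j\cdot z=\log(1+\sigma_j^{1/(2q)}e^{i\vartheta_j})$, $j\in I$. The measure being integrated becomes $(q/2)^nd\sigma\,d\vartheta$. On $\{\Psi<1\}$, outside a null set, $\sigma$ lies in the open simplex $\Delta=\{\sigma_j>0,\ \sum\sigma_j<1\}$. So~\eqref{eq:mass} gives
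\[
\sum_I\vol\{(\sigma,\vartheta)\in\Delta\times(-\pi,\pi)^I:\ z_{I,q}(\sigma,\vartheta)\in\Omega\}\ge\frac{(2\pi)^n}{n!}.
\]
As $q\to\infty$ we have $z_{I,q}(\sigma,\vartheta)\to z_I(\vartheta)$. So a pair $(\sigma,\vartheta)$ that lies in the $I$-th set for infinitely many $q$ has $\vartheta\in S_I$. Since $\vol(\Delta)=1/n!$, the reverse Fatou lemma gives
\begin{equation}\label{eq:SI}
\sum_I\vol(S_I)\ge(2\pi)^n.
\end{equation}

\smallskip
\emph{Upper bound.} Let $U=\{y\in\R^n:|a_j\cdot y|<\pi/2\text{ for all }j\}$. For $y\in U$, lift each $p_j$ to the height $h_j(y)=\log(2\cos(a_j\cdot y))$.

For almost every $y$ these heights induce a regular triangulation of $K$. To see this, let $\sum\gamma_ja_j=0$ be one of the finitely many circuits, and pick $j$ with $\gamma_j\ne0$. The vectors $\pm a_1,\dots,\pm a_r$ are distinct vertices of their convex hull, so they define distinct facets of $\overline U$. Near a relatively interior point of the facet $a_j\cdot y=\pi/2$, the height $h_j$ is unbounded and the other heights are bounded. Thus the real-analytic function $\sum_l\gamma_lh_l$ is not identically zero on $U$, and it vanishes only on a null set.

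The linear map $\vartheta\mapsto y=\operatorname{Im}z_I(\vartheta)$ sends $S_I$ onto a set $U_I\subset U$, and $\vol(S_I)=2^nV_I\vol(U_I)$. For $\vartheta\in S_I$, consider the affine function $p\mapsto(p,1)\cdot\operatorname{Re}z_I(\vartheta)$. Its value at $p_j$ is at most $h_j(y)$ for all $j$, with equality for $j\in I$. So, for almost every $y\in U$, the sets $I$ with $y\in U_I$ index distinct simplices of one triangulation of $K$. Therefore
\[
\sum_I\vol(S_I)=2^n\int_U\sum_{I:\,y\in U_I}V_I\,dy\le2^n\Vol(K)\vol(U).
\]
Finally, integrating first in the last coordinate,
\[
\frac{\vol(U)}{\pi^n}=\int_{\R^d}\max\{0,1-\wid_\ell(K)\}\,d\ell=\frac{\vol((K-K)^\circ)}{d+1}.
\]
Together with~\eqref{eq:SI}, this proves the statement.
\end{proof}

\begin{corollary}\label{coro:makai}
A convex body $K\subset\R^d$ of width $w$ has $\Vol(K)\ge(d+1)(w/2)^d$.
\end{corollary}

\begin{proof}
The symmetric convex body $w(K-K)^\circ$ has no non-zero lattice point in its interior. Minkowski's theorem gives $\vol((K-K)^\circ)\le(2/w)^d$, and Proposition~\ref{prop:makai} applies.
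\end{proof}

\section{The flatness constant and the finiteness threshold width}\label{sec:threshold}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Let $K\subset\R^d$ be hollow of width $w$, and let $\pi:\R^d\to\R^k$ be given by Theorem~\ref{thm:proj}. Non-zero integer functionals on $\R^k$ pull back to non-zero integer functionals on $\R^d$, so $\wid(\pi K)\ge w$. By Corollary~\ref{coro:makai},
\[
(k+1)(w/2)^k\le\Vol(\pi K)\le d^k.
\]
Since $(k+1)^{1/k}$ decreases with $k$, we get $w\le2d\,(k+1)^{-1/k}\le2d\,(d+1)^{-1/d}$. The matching lower bound $\Flt(d)\ge2d-O(\sqrt d)$ is the theorem of~\cite{MSW}.
\end{proof}

For the lower bound in Theorem~\ref{thm:main} we need lattice polytopes. Theorem~\ref{thm:flat} controls how much width is lost in passing to an integer hull.

\begin{lemma}\label{lemma:hull}
If a convex body $K\subset\R^k$ has width $w>4k$, then $\conv(K\cap\Z^k)$ is a lattice $k$-polytope of width at least $w-4k$.
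\end{lemma}

\begin{proof}
Put $t=2k/w<1/2$. For $p\in K$, the body $(1-t)p+tK\subset K$ has width $2k$, so it contains a lattice point by Theorem~\ref{thm:flat}. Given a non-zero integer functional $\ell$, apply this to a maximizer and to a minimizer of $\ell$ on $K$. We get two lattice points of $K$ on which $\ell$ differs by at least $(1-2t)\wid_\ell(K)\ge w-4k$.
\end{proof}

The next proof uses the direct sum construction of Codenotti and Santos~\cite{CS}.

\begin{proposition}\label{prop:lower}
For all $k,m\ge1$ we have $w_H(km)\ge m\Flt(k)-4k$.
\end{proposition}

\begin{proof}
Let $K\subset\R^k$ be hollow of width $w$. We show that $w_H(km)\ge mw-4k$, and may assume $mw>4k$. If $K$ contains no lattice point, dilate it from an interior point until it first does. This keeps it hollow and does not decrease its width. After a lattice translation we may thus assume $0\in K$.

Let $P=\conv(mK\cap\Z^k)$. Let $Q\subset(\R^k)^m$ be the convex hull of $m$ copies of $P$, one in each factor. A non-zero integer functional is non-zero on some factor. So, by Lemma~\ref{lemma:hull}, $Q$ is a lattice $km$-polytope of width at least $mw-4k$.

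Suppose that $x=(x_1,\dots,x_m)$ is an interior lattice point of $Q$. The projection of $Q$ to each factor is $P$, so $x_i/m\in\inter K$ for all $i$. In particular $x_i\ne0$, as $K$ is hollow. Moreover $(1+\varepsilon)x\in Q$ for some $\varepsilon>0$, so $x_i\in t_iK$ for some $t_i>0$ with $\sum t_i<m$. Choose $i$ with $t_i<1$. Then $x_i$ lies on the segment from $x_i/m\in\inter K$ to $x_i/t_i\in K$, and it differs from the second endpoint. Hence $x_i\in\inter K$, a contradiction. So $Q$ is hollow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is~\eqref{eq:sandwich} combined with Theorem~\ref{thm:flat} in dimension $d-1$.

For the lower bound let $d$ be large, and put $k=\lfloor d^{2/3}\rfloor$ and $m=\lfloor(d-2)/k\rfloor$. Then $km\ge d-2-k$ and $m\sqrt k=O(d^{2/3})$. By the monotonicity of $w^\infty$, inequality~\eqref{eq:sandwich}, Proposition~\ref{prop:lower} and~\cite{MSW},
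\begin{align*}
w^\infty(d)&\ge w^\infty(km+2)\ge w_H(km)\\
&\ge m\big(2k-O(\sqrt k)\big)-4k=2d-O(d^{2/3}).\qedhere
\end{align*}
\end{proof}

\begin{thebibliography}{ACMS21}

\bibitem[AS95]{AS} U.~Angehrn and Y.-T.~Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. \textbf{122} (1995), 291--308.

\bibitem[ACMS21]{ACMS} G.~Averkov, G.~Codenotti, A.~Macchia and F.~Santos, \emph{A local maximizer for lattice width of $3$-dimensional hollow bodies}, Discrete Appl. Math. \textbf{298} (2021), 129--142.

\bibitem[BLPS99]{BLPS} W.~Banaszczyk, A.~E.~Litvak, A.~Pajor and S.~J.~Szarek, \emph{The flatness theorem for nonsymmetric convex bodies via the local theory of Banach spaces}, Math. Oper. Res. \textbf{24} (1999), 728--750.

\bibitem[BHHS21]{BHHS} M.~Blanco, C.~Haase, J.~Hofmann and F.~Santos, \emph{The finiteness threshold width of lattice polytopes}, Trans. Amer. Math. Soc. Ser.~B \textbf{8} (2021), 399--419; arXiv:1607.00798.

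\bibitem[BS16]{BS} M.~Blanco and F.~Santos, \emph{Lattice $3$-polytopes with few lattice points}, SIAM J. Discrete Math. \textbf{30} (2016), 669--686.

\bibitem[CS20]{CS} G.~Codenotti and F.~Santos, \emph{Hollow polytopes of large width}, Proc. Amer. Math. Soc. \textbf{148} (2020), 835--850.

\bibitem[Dem93]{Dem93} J.-P.~Demailly, \emph{Monge--Amp\`ere operators, Lelong numbers and intersection theory}, in: Complex Analysis and Geometry, Plenum, New York, 1993, 115--193.

\bibitem[Dem12]{Dem12} J.-P.~Demailly, \emph{Analytic Methods in Algebraic Geometry}, International Press, Somerville, 2012.

\bibitem[HZ00]{HZ} C.~Haase and G.~M.~Ziegler, \emph{On the maximal width of empty lattice simplices}, European J. Combin. \textbf{21} (2000), 111--119.

\bibitem[JM12]{JM} M.~Jonsson and M.~Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012), 2145--2209.

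\bibitem[JoM08]{JoM} S.-Y.~Jow and E.~Miller, \emph{Multiplier ideals of sums via cellular resolutions}, Math. Res. Lett. \textbf{15} (2008), 359--373; arXiv:math/0703299.

\bibitem[KL88]{KL} R.~Kannan and L.~Lov\'asz, \emph{Covering minima and lattice-point-free convex bodies}, Ann. of Math. (2) \textbf{128} (1988), 577--602.

\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer, Berlin, 2004.

\bibitem[LRR26]{LRR} B.~Letwin, V.~Reis and T.~Rothvoss, \emph{Strongly log-concave measures and lattices}, preprint, 2026, arXiv:2610.29238.

\bibitem[LX26]{LX} Y.~Lian and F.~Xue, \emph{A note on consequences of Mahler's inequalities}, preprint, 2026, arXiv:2610.34396.

\bibitem[MSW22]{MSW} L.~Mayrhofer, J.~Schade and S.~Weltge, \emph{Lattice-free simplices with lattice width $2d-o(d)$}, in: Integer Programming and Combinatorial Optimization (IPCO 2022), Springer, 2022; arXiv:2111.08483.

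\bibitem[Ope26a]{OF} OpenAI, \emph{Fujita's freeness conjecture}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Ope26b]{OM} OpenAI, \emph{The symmetric Mahler conjecture and its equality cases}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[RR23]{RR} V.~Reis and T.~Rothvoss, \emph{The subspace flatness conjecture and faster integer programming}, in: 64th IEEE Symposium on Foundations of Computer Science (FOCS), 2023.

\bibitem[Rud00]{Rud} M.~Rudelson, \emph{Distances between non-symmetric convex bodies and the $MM^*$-estimate}, Positivity \textbf{4} (2000), 161--178.

\bibitem[Tak06]{Tak} S.~Takagi, \emph{Formulas for multiplier ideals on singular varieties}, Amer. J. Math. \textbf{128} (2006), 1345--1362.

\bibitem[XZ21]{XZ} C.~Xu and Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021), 149--176.

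\end{thebibliography}

\end{document}
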